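\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Optimal bounds for $\ell$-power isogenies]{Optimal bounds for $\ell$-power isogenies\\ of elliptic curves over number fields}
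\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G05, 11G18, 11F67}
\keywords{elliptic curves, isogenies, torsion, modular curves, sporadic points}

\begin{document}

\begin{abstract}
Fix a prime $\ell$. We prove that a cyclic isogeny of $\ell$-power degree between elliptic curves over a number field of degree $d$ has degree $O_\ell(d^2)$, unless the curves have complex multiplication by a field in which $\ell$ splits. We also prove that an elliptic curve with full $\ell^n$-torsion requires a field of degree $\gg_\ell\ell^{2n}$. Both bounds are optimal up to the constant. We use the global method of Derickx and Najman on a twist of $X_1(\ell^m)$. Tables of analytic ranks are replaced by a proof that, in a suitable part of the Jacobian, a Hecke correspondence of degree bounded independently of $m$ kills all factors of positive rank.
\end{abstract}

\maketitle

\section{Introduction}

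Let $K$ be a number field of degree $d$ and $E$ an elliptic curve over $K$. Merel \cite{merel} bounded the torsion of $E(K)$ in terms of $d$, and Parent \cite{parent} gave a bound for its $\ell$-primary part that is exponential in $d$. The possible torsion groups are now known for $d\leq6$. The list begins with Mazur \cite{mazur}, and its most recent entries are due to Derickx and Najman \cite{DN} and Najman \cite{N5,N6}. These classifications proceed level by level, using computed analytic ranks of newforms. Behind them is a question about all levels at once: how small can the degree of a non-cuspidal point on a modular curve be?

For isogenies less is known than for torsion. Fix a prime $\ell$. Manin \cite{manin} proved that $X_0(\ell^n)(K)$ is finite for fixed $K$ and large $n$. The theorems of Faltings, Frey \cite{frey} and Abramovich \cite{abramovich}, together with Serre's open image theorem, show that the cyclic $\ell$-power isogenies of non-CM curves are bounded in terms of $\ell$ and $d$. This is a special case of a theorem of Cadoret and Tamagawa \cite{CT}. The argument does not control the dependence on $d$. Yap \cite{yap} reports an extension of Manin's method to bounded degree, and Bourdon \cite{bourdon} gives a recent account of the related uniformity questions. We know of no bound polynomial in $d$ in the literature.

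We determine the correct order of magnitude.

\begin{theorem}\label{thm:main}
For every prime $\ell$ there is a constant $C(\ell)$ with the following property. Let $E$ be an elliptic curve over a number field $K$ of degree $d$ with a $K$-rational cyclic isogeny of degree $\ell^n$. Then
\[
\ell^n\leq C(\ell)\,d^2,
\]
unless $E$ has complex multiplication by an order in a field in which $\ell$ splits.
\end{theorem}

In particular, every point of $X_0(\ell^n)$ of degree less than $C(\ell)^{-1/2}\ell^{n/2}$ is a cusp or a CM point. The same method applies to the torsion groups $\Z/\ell^n\Z\times\Z/\ell^n\Z$.

\begin{theorem}\label{thm:full}
For every prime $\ell$ there is a constant $C(\ell)$ such that, if $E$ is an elliptic curve over a number field $K$ of degree $d$ and $E[\ell^n]\subseteq E(K)$, then $\ell^{2n}\leq C(\ell)\,d$.
\end{theorem}

Both bounds are attained up to the constant, and the exception in Theorem~\ref{thm:main} is necessary (Remark~\ref{rem:sharp}). We do not make $C(\ell)$ explicit, and we prove nothing uniform in $\ell$. For a single point of order $\ell^n$ one expects $\ell^n\ll_\ell d$, which our method does not reach.

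\subsection*{Outline of the proof and of the paper}
The global method \cite[Proposition 4.3]{DN}, \cite[\S4]{N6} applies to a rational divisor a Hecke operator that kills the Mordell--Weil group. The result is principal, and so it vanishes if its degree is below the gonality. The difficulty at large level is to find such an operator of small degree. Derickx and Stoll \cite{DS} obtain asymptotic results at prime level from conjectures on the scarcity of newforms of unexpected rank.

We prove a statement of this kind for $\ell$-power level. Section~\ref{sec:levelone} supplies non-vanishing in level one. Section~\ref{sec:exceptional} transfers it to weight $2$, and shows that the number of exceptional newforms attached to each character is bounded. Here we use congruences between logarithms of Heegner points, an idea from \cite{BDP,KL}, and we count with modules over an Iwasawa algebra as in \cite{CE}.

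Section~\ref{sec:global} introduces a twist of $X_1(\ell^m)$ on which these characters come from automorphisms. The exceptional Hecke eigenvalues are roots of polynomials whose coefficients are short sums of roots of unity, and this gives an operator of bounded degree. The study of Hecke fields of bounded degree over a cyclotomic tower goes back to Hida \cite{hida}; see also \cite{stubley}. In Section~\ref{sec:tree} we construct points of small degree on the twist, using the Galois action on the isogeny tree as in \cite{elkies}. Section~\ref{sec:proofs} completes the proofs. No machine computation is used.

\section{Notation and auxiliary results}\label{sec:prelim}

We fix $\ell$, a prime $p\in\{3,5\}$ different from $\ell$, and embeddings of $\Qbar$ into $\C$ and $\Qbar_\ell$. All constants depend only on $\ell$. For a newform $f$ of weight $2$, we write $A_f$ for its abelian variety. Put
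\[
G=\PGL_2(\Z_\ell),\qquad G_m=\ker\bigl(G\to\PGL_2(\Z/\ell^m\Z)\bigr),
\]
and let $\Lambda=\Z_\ell[[G]][1/\ell]$ and $\Lambda_2=\Z_\ell[[G_2]][1/\ell]$. We regard elements of $\Lambda$ as measures on $G$.

The following results are quoted from the literature.

\begin{itemize}
\item (\emph{Abramovich \cite{abramovich}}) The gonality of $X_1(N)_\C$ is $\gg N^2$.
\item (\emph{Shimura \cite{shimura}, Kato \cite[Corollary 14.3]{kato}}) For a newform $f$ of weight $2$, the condition $L(f,1)\neq0$ is invariant under Galois conjugation and implies that $A_f(\Q)$ is finite.
\item (\emph{Katz \cite[Appendix]{katz}}) Reduction at an odd prime of good reduction is injective on the rational torsion of an abelian variety over $\Q$.
\item (\emph{Bump--Friedberg--Hoffstein \cite{BFH}}) Let $f$ be a newform of even weight $k$, trivial character and root number $+1$. Let $S$ be a finite set of primes containing those dividing the level. There are a real and an imaginary quadratic field, split at $S$, whose characters $\chi,\chi'$ satisfy $L(f\otimes\chi,k/2)\neq0$ and $L'(f\otimes\chi',k/2)\neq0$.
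\item (\emph{Gross--Zagier \cite{GZ}}) Let $f\in S_2(\Gamma_0(M))$ be a newform, and let $F$ be imaginary quadratic of odd discriminant, split at all primes dividing $M$. The $f$-component of the Heegner point in $J_0(M)(F)\otimes\Qbar$ is non-zero if and only if $L'(f/F,1)\neq0$.
\item (\emph{The $\ell$-adic analytic subgroup theorem \cite{FP}}) Let $A/\Qbar$ be an abelian variety and $W\subseteq\Lie A$ a $\Qbar$-subspace. If $y\in A(\Qbar)$ has infinite order and $\log y\in W\otimes\C_\ell$, then $\Lie B\subseteq W$ for some non-zero abelian subvariety $B$.
\item (\emph{Lazard \cite{lazard}, Harris \cite{harris}}) The ring $\Lambda_2$ is a Noetherian domain. The $G_m$-coinvariants of a finitely generated torsion $\Lambda_2$-module have dimension $O(\ell^{2m})$, with a constant depending on the module.
\item (\emph{Kohnen--Zagier \cite{KZ}}) Let $w$ be even and let $f\in S_{2w}(\SL_2(\Z))$ be an eigenform. There is a cusp form $\sum c(n)q^n$ of weight $w+\frac12$ on $\Gamma_0(4)$, with algebraic coefficients, such that for positive fundamental discriminants $D$, including $D=1$, we have $c(D)=0$ if and only if $L(f\otimes\chi_D,w)=0$. If $c(1)=0$, then $c(n^2)=0$ for all $n$.
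\item (\emph{Nicolas--Serre \cite{NS}}) Let $\Delta=\sum_{n>0\text{ odd}}q^{n^2}\in\F_2[[q]]$. The odd Hecke operators preserve the span of the odd powers of $\Delta$, and their completed algebra there is $\F_2[[T_3,T_5]]$. In particular, each of them acts on any given element as a polynomial in $T_3$ and $T_5$.
\end{itemize}

We also need an easy case of Loxton's theorem \cite{loxton}.

\begin{lemma}\label{lem:loxton}
Let $n$ divide $(\ell-1)\ell^s$ for some $s$. If all conjugates of $\beta\in\Z[\zeta_n]$ have absolute value at most $R$, then $\beta=\sum b_i\zeta_n^i$ with $b_i\in\Z$ and $\sum|b_i|$ bounded in terms of $R$ and $\ell$.
\end{lemma}

\begin{proof}
Put $n_0=\gcd(n,(\ell-1)\ell)$. The powers $\zeta_n^i$ with $0\leq i<n/n_0$ form a basis of $\Z[\zeta_n]$ over $\Z[\zeta_{n_0}]$, and the quotient of two distinct ones has relative trace $0$. Write $\beta=\sum\beta_i\zeta_n^i$ in this basis. The mean of $|\beta|^2$ over all embeddings is then the sum of the means of the $|\beta_i|^2$. For a non-zero algebraic integer this mean is at least $1$. So at most $R^2$ of the $\beta_i$ are non-zero, and they lie in a finite set depending only on $R$ and $\ell$.
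\end{proof}

\section{Central values in level one}\label{sec:levelone}

\begin{proposition}\label{prop:levelone}
If $w$ is even, then $L(f,w)\neq0$ for every eigenform $f\in S_{2w}(\SL_2(\Z))$.
\end{proposition}

\begin{proof}
Let $g=\sum c(n)q^n$ be the form of Kohnen and Zagier, and put
\[
g_1=\sum_{n\equiv1\ (8)}c(n)q^n.
\]
Bump--Friedberg--Hoffstein with $S=\{2\}$ gives $g_1\neq0$.

We first reduce $g_1$ modulo $2$. Write $\theta=\sum_{n\in\Z}q^{n^2}=\theta_0+\theta_1$ according to the parity of $n$, and let $\mathcal F=\sum_{n>0\text{ odd}}\sigma_1(n)q^n$. The classical theta identities give
\[
\mathcal F=\tfrac12\theta_0\theta_1(\theta_0^2+\theta_1^2),\qquad \theta_0=\theta(q^4),\qquad\theta_1^4=16\mathcal F(q^4).
\]
The forms on $\Gamma_0(4)$ are generated by $\theta$ and $\mathcal F$, so $g$ is a homogeneous polynomial of degree $2w+1\equiv1\pmod4$ in $\theta_0,\theta_1$. Its part with exponents $1$ modulo $4$ is therefore $\theta_1B(q^4)$ with $B\in M_w(\Gamma_0(4))$. Hence
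\[
g_1=\theta_1\cdot(U_2B)(q^8),\qquad U_2B\in M_w(\Gamma_0(4)).
\]
The forms $\theta^{2w-4i}\mathcal F^i=q^i+\cdots$ are an integral triangular basis of $M_w(\Gamma_0(4))$. Modulo $2$ we have $\theta\equiv1$ and $\mathcal F\equiv\theta_1/2\equiv\Delta$. So a scalar multiple of $g_1$ reduces, modulo a prime above $2$, to
\[
h=\Delta R(\Delta^8),\qquad 0\neq R\in\overline\F_2[X].
\]

Suppose that $L(f,w)=0$. Then the coefficients of $h$ at squares vanish. An integer $3^i5^j$ is either a square or not congruent to $1$ modulo $8$, so $a_{3^i5^j}(h)=0$ for all $i,j$. Now regard $h$ as a form of integral weight and level one modulo $2$. The operators $T_{3^i5^j}$ span the polynomials in $T_3,T_5$, so $a_1(th)=0$ for every such polynomial $t$. By Nicolas--Serre, $a_n(h)=a_1(T_nh)=0$ for all odd $n$. Thus $h=0$, a contradiction.
\end{proof}

\section{The exceptional newforms}\label{sec:exceptional}

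Call a newform \emph{admissible} if it has weight $2$, trivial character and $\ell$-power level. Call it \emph{exceptional} if moreover it has root number $+1$ and $L(f,1)=0$.

\subsection{A module of modular symbols}
Let $\Gamma=\PGL_2(\Z)$, let $\mathcal D$ be the group of divisors of degree $0$ on $\mathbb P^1(\Q)$, and put
\[
\cM^0=\Z_\ell[[G]]\otimes_{\Z[\Gamma]}\mathcal D,\qquad \cM=\cM^0[1/\ell].
\]
By Manin's continued fraction argument, the left module $\cM^0$ is generated by $e=1\otimes\{0,\infty\}$. For $\ell\nmid r$ put
\[
T_r(a\otimes\delta)=\sum_g ag^{-1}\otimes g\delta,
\]
where $g$ runs over the integer matrices of determinant $r$ modulo $\SL_2(\Z)$ on the left. Let $\TT$ be the closure of the $\Z_\ell$-algebra generated by the $T_r$ in $\End_{\Z_\ell[[G]]}(\cM^0)$. It is compact and commutative. Put $A_p=T_p-p-1$.

For an open subgroup $U\subseteq G$, let $S(U)$ be the space of $\Qbar_\ell$-valued functionals on $\Q_\ell[U\backslash G]\otimes_\Lambda\cM$. The Eichler--Shimura isomorphism gives three descriptions.

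\begin{enumerate}
\item[(i)] The cuspidal part of $S(G_m)$ is $\bigoplus_f\pi_f^{G_m}$, where $f$ runs over the admissible newforms and $\pi_f$ is the local representation of $f$ at $\ell$. On the $f$-summand, $\TT$ acts by a continuous character $\lambda_f$ with $\lambda_f(T_r)=a_r(f)$.
\item[(ii)] Let $\mathsf A\subset G$ be the diagonal torus. The group $\Gamma$ is transitive on $\mathsf AG_m\backslash G$. So, after rescaling the upper half plane by $\ell^m$, the space $S(\mathsf AG_m)$ is the plus part of the weight $2$ modular symbols for $\Gamma_0(\ell^{2m})$. Evaluation at $e$ is evaluation at $\{0,\infty\}$.
\item[(iii)] Let $\kappa$ be odd and $W_\kappa=\operatorname{Sym}^{2\kappa}(\Q_\ell^2)\otimes\det^{-\kappa}$. Evaluation at $e$ identifies $\Hom_\Lambda(\cM,W_\kappa)$ with the odd period polynomials, and hence, after extending scalars, with $S_{2\kappa+2}(\SL_2(\Z))$. On the symbol of an eigenform $f$, the operator $T_r$ acts by $a_r(f)r^{-\kappa}$. The middle coefficient $\mu:W_\kappa\to\Q_\ell$ is $\mathsf A$-invariant, and it is non-zero on the period polynomial of $f$ if and only if $L(f,\kappa+1)\neq0$.
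\end{enumerate}

Let $I\subseteq\TT$ be the intersection of the kernels of the $\lambda_f$ with $f$ exceptional.

\subsection{Logarithms of Heegner points}

\begin{lemma}\label{lem:heegner}
If $f$ is admissible and $L(f,1)\neq0$, then $\lambda_f(I)\neq0$.
\end{lemma}

\begin{proof}
Choose an imaginary quadratic field $F$, split at $2$, $3$ and $\ell$, with $L'(f/F,1)\neq0$. Let $\mathfrak l\mid\ell$ be the prime given by our embedding $F\subset\Q_\ell$. The Heegner points
\[
y_n=\sum_{\End E=\mathcal O_F}\bigl((E,E[\mathfrak l^n])-\infty\bigr)\in J_0(\ell^n)(F)
\]
are compatible with both degeneracy maps. For $h\in S_2(\Gamma_0(\ell^n),\Qbar_\ell)$, let $\log_h$ be the abelian logarithm attached to $h\,dq/q$. Put $\mathcal L(h)=\log_h(y_n)$, which is independent of $n$.

We claim that $\mathcal L(h)\in\Z_\ell$ if $h\in\Z_\ell[[q]]$ and $U_\ell h=0$. Let $\mathcal O=W(\overline\F_\ell)$. The ordinary locus of $X_0(\ell^n)$ on which the subgroup is multiplicative contains $\infty$, and $j$ identifies it with the ordinary locus of the $j$-line. By the $q$-expansion principle, $h\,dq/q$ is integral there. Each $x=(E,E[\mathfrak l^n])$ is an $\mathcal O$-point of this locus. On its residue disc we can therefore write
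\[
h\,dq/q=\sum_{k\geq1}b_kt^{k-1}dt,\qquad t=j-j(x),\quad b_k\in\mathcal O.
\]
Let $x'$ be the point of the locus given by $E/E[\mathfrak l]$, and write $U_\ell x'=x_1+\dots+x_\ell$. By Kronecker's congruence, $\prod_i(1-t(x_i)X)$ lies in $1+\ell X\mathcal O[X]$. So the $x_i$ lie in the disc of $x$, and taking the logarithm of this polynomial gives $\frac1k\sum_it(x_i)^k\in\ell\mathcal O$ for all $k\geq1$. As $U_\ell h=0$ and $U_\ell\infty=\ell\infty$,
\[
0=\sum_i\log_h(x_i-\infty)=\ell\log_h(x-\infty)+\sum_k\frac{b_k}k\sum_it(x_i)^k.
\]
Hence $\log_h(x-\infty)\in\mathcal O$. Since $y_n$ is defined over $\Q_\ell$, the claim follows.

For fixed $n$, the coefficients $a_r$ with $\ell\nmid r$ span the dual of the lattice of such forms $h$. So $\mathcal L=\sum c_ra_r$ on that lattice, for finitely many $c_r\in\Z_\ell$. Put $z_n=\sum c_rT_r$, and let $z\in\TT$ be a limit point of the $z_n$. For admissible $g$, apply this identity to $g(q)-a_\ell(g)g(q^\ell)$. We obtain
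\[
\lambda_g(z)=\bigl(1-a_\ell(g)/\ell\bigr)\mathcal L(g),\qquad a_\ell(g)\in\{0,\pm1\}.
\]
If $g$ is exceptional, then $L(g,s)$ has at least a double zero at $1$, so $\mathcal L(g)=0$ by Gross--Zagier. Thus $z\in I$.

It remains to show that $\mathcal L(f)\neq0$. The Heegner point has infinite order in $A_f$. If $\mathcal L(f)=0$, the analytic subgroup theorem gives a non-zero abelian subvariety of $(A_f)_{\Qbar}$ on which the differential of $f$ vanishes. The sum $B$ of its Hecke translates has the same property, so $0\neq B\neq A_f$. Then $H_1(B,\Q)$ has dimension $1$ over the Hecke field of $f$. This is impossible, since that field is totally real.
\end{proof}

\subsection{Counting}

\begin{proposition}\label{prop:torsion}
The module $\cM/I\cM$ is torsion over $\Lambda_2$.
\end{proposition}

\begin{proof}
Otherwise it has a non-zero $\Lambda_2$-linear map to $\Lambda_2$, as it is finitely generated over this Noetherian domain. Since $\Lambda$ is coinduced from $\Lambda_2$, we get a non-zero $\Lambda$-linear map $\varphi:\cM\to\Lambda$ that kills $I\cM$. In particular $\varphi(e)\neq0$.

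We show that $\varphi(e)$ acts non-trivially on some $W_\kappa$ with $\kappa$ odd. Choose $x,y\in\C_\ell$ algebraically independent over $\Q_\ell$, and define a function on $G$ by
\[
\xi\begin{pmatrix}a&b\\c&d\end{pmatrix}=\frac{(axy+bx+cy+d)^2}{ad-bc}.
\]
It is continuous and nowhere zero, and $\xi^2$ is injective. By Kaplansky's Stone--Weierstrass theorem, the polynomials in $\xi^2$ are dense in $C(G,\C_\ell)$. So the odd powers of $\xi$ also span a dense subspace. As $\xi^\kappa$ is a linear combination of matrix coefficients of $W_\kappa$, there are an odd $\kappa$ and $v\in W_\kappa$ with $\varphi(e)v\neq0$.

Thus $\Phi(\cdot)=\varphi(\cdot)v$ is a non-zero element of $\Hom_\Lambda(\cM,W_\kappa)$. Decompose it into eigensymbols using (iii). Their systems of eigenvalues away from $\ell$ are linearly independent, $A_p$ kills none of them by Deligne's bound, and all their central values are non-zero by Proposition~\ref{prop:levelone}. Hence, for some $r$ prime to $\ell$,
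\[
\int_G\mu(gv)\,d\varphi(T_rA_pe)(g)=\mu\bigl(\Phi(T_rA_pe)\bigr)\neq0.
\]
The integrand is a continuous function on $\mathsf A\backslash G$. Approximate it by a function $\psi$ on some $\mathsf AG_m\backslash G$. Then $\Psi(\cdot)=\int\psi\,d\varphi(\cdot)$ is an element of $S(\mathsf AG_m)$ that is killed by $I$ and satisfies $\Psi(T_rA_pe)\neq0$.

By (ii), $\Psi$ is the sum of a boundary symbol and of components belonging to admissible newforms $f$ with $\lambda_f(I)=0$. The boundary symbol vanishes on $T_rA_pe$, which is a closed cycle on $X_0(\ell^{2m})$. Each of these $f$ has $L(f,1)=0$ by Lemma~\ref{lem:heegner}. So all the forms $f(q^{\ell^i})$ have period $0$ along $\{0,\infty\}$, and the $f$-component also vanishes on $T_rA_pe$. This is a contradiction.
\end{proof}

From now on $N\geq\ell^3$ is a power of $\ell$. Put $N'=N$ for odd $\ell$, and $N'=2N$ for $\ell=2$. Let $\eta$ be an odd primitive character modulo $N'$. Then $\eta^{-2}$ has conductor $N$, so each newform $g\in S_2(N,\eta^{-2})$ is principal series at $\ell$, with one unramified character. The twist $f=g\otimes\eta$ is admissible, and $\pi_f$ is induced from a pair $(\nu,\nu^{-1})$ with $\nu|_{\Z_\ell^\times}=\eta^{\pm1}$. Its root number is $-\eta(-1)=+1$. Let $\mathcal E(\eta)$ be the set of these twists $f$ for which $L(f,1)=0$.

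\begin{proposition}\label{prop:bounded}
The size of $\mathcal E(\eta)$ is bounded independently of $N$ and $\eta$.
\end{proposition}

\begin{proof}
Write $N'=\ell^m$. For each $f\in\mathcal E(\eta)$, the space $\pi_f^{G_m}$ has dimension $\ell^{m-1}(\ell+1)$ and is killed by $I$. By Proposition~\ref{prop:torsion} and Harris' bound, the part of $S(G_m)$ killed by $I$ has dimension $O(N^2)$. Since $f$ determines $\eta$ up to inversion, (i) gives
\[
\sum_\eta\#\mathcal E(\eta)=O(N).
\]
Each $\eta$ has $\gg N$ Galois conjugates, and by Shimura's theorem they all contribute equally.
\end{proof}

\section{The global method on a twist of $X_1(N)$}\label{sec:global}

Let $\mu^*_{N'}$ be the $\Q$-scheme of primitive $N'$-th roots of unity. Let $Y_N$ be the quotient of $X_1(N)\times\mu_{N'}^*$ by the relation
\[
(E,P,\zeta)\sim(E,aP,\zeta^{a^2}),\qquad a\in(\Z/N\Z)^\times.
\]
This makes sense because $a$ determines $a^2$ modulo $N'$. The curve $Y_N$ is defined over $\Q$ and has good reduction away from $\ell$. Each of its geometric components is isomorphic to $X_1(N)$, since $a^2\equiv1\pmod{N'}$ forces $a\equiv\pm1\pmod N$. Let $J=\operatorname{Pic}^0(Y_N)$.

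For $b\in\Theta:=(\Z/N'\Z)^\times$ and a prime $r\neq\ell$, define
\[
[b](E,P,\zeta)=(E,P,\zeta^b),\qquad T_r(E,P,\zeta)=\sum_{\#C=r}(E/C,P\bmod C,\zeta^r).
\]
These operators commute and are defined over $\Q$. The Eichler--Shimura relation $T_r=\mathrm{Frob}_r+\langle r\rangle\mathrm{Ver}_r$ on $X_1(N)$ becomes
\begin{equation}\label{eq:ES}
T_r=\mathrm{Frob}_r+\mathrm{Ver}_r\quad\text{on }J_{\F_r}.
\end{equation}
By Katz's result, $A_p=T_p-p-1$ therefore kills the torsion of $J(\Q)$.

Put $u=1+N'/\ell\in\Theta$. It is a square of order $\ell$, and a character of $\Theta$ is primitive exactly when it is non-trivial on $u$.

\begin{lemma}\label{lem:operator}
Let $B=(1-[-1])(1-[u])J$. There is a monic polynomial $R\in\Z[\Theta][X]$ such that $R(T_p)B(\Q)$ is finite. Its degree and the sum of the absolute values of its integer coefficients are bounded independently of $N$.
\end{lemma}

\begin{proof}
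By the definition of $Y_N$, the differentials of $B$ have a basis of eigenvectors indexed by pairs $(g,\eta)$, with $\eta$ odd and primitive and $g\in S_2(N,\eta^{-2})$ a newform. On such a vector, $[b]$ acts by $\eta(b)$ and $T_r$ acts by $a_r(f)$, where $f=g\otimes\eta$. By \eqref{eq:ES} and Faltings' isogeny theorem, the corresponding factor of $B$ is isogenous to a power of $A_f$. It has rank $0$ unless $f\in\mathcal E(\eta)$.

The polynomial
\[
\prod_{f\in\mathcal E(\eta)}(X-a_p(f))
\]
has coefficients in $\Z[\eta]$ by Shimura's theorem. Its degree is bounded by Proposition~\ref{prop:bounded}, and all conjugates of its roots have absolute value at most $2\sqrt p$. By Lemma~\ref{lem:loxton}, it is the image under $\eta$ of a monic $R_\eta\in\Z[\Theta][X]$ of bounded size. Then $R_\eta(T_p)$ kills the exceptional eigenvectors for $\eta$ and for all its conjugates. The number of Galois orbits of primitive characters of $\Theta$ is bounded, so we take $R=\prod R_\eta$ over representatives of the odd ones.
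\end{proof}

\begin{proposition}\label{prop:global}
There is $c_0>0$ such that every non-cuspidal non-CM point $y\in Y_N(\Qbar)$ of degree at most $c_0N^2$ is Galois conjugate to $[-1]y$ or to $[u]y$.
\end{proposition}

\begin{proof}
Let $D$ be the sum of the conjugates of $y$, and put $Z=(1-[-1])(1-[u])D$. As $[u]$ preserves each geometric component, $Z$ has a class in $J(\Q)$, and a multiple of this class lies in $B(\Q)$. So $A_pR(T_p)Z$ is principal. Its polar part has degree $O(\deg D)$. For small $c_0$, Abramovich's bound on each component gives the equality of divisors
\[
A_pR(T_p)Z=0.
\]

Suppose that $Z\neq0$. The $p$-isogenies make the non-CM $j$-invariants into a union of $(p+1)$-regular trees. In one tree meeting $j(\operatorname{supp}Z)$, take an extremal vertex $j_0$ of the convex hull of that set. The operator $A_pR(T_p)$ is monic in $T_p$, of degree $s$ say, and its coefficients preserve $j$. Choose $j_1$ at distance $s$ from $j_0$, in a direction leading away from the hull. The part of $A_pR(T_p)Z$ above $j_1$ is then the part of $Z$ above $j_0$, transported bijectively along the path from $j_0$ to $j_1$. It is non-zero, a contradiction.

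Hence $D+[-u]D=[-1]D+[u]D$. Each of the four terms is a closed point, so $D=[-1]D$ or $D=[u]D$.
\end{proof}

We will use this in terms of matrices. Let $y=(E,P,\zeta)$ with $E$ defined over $\Q(j(E))$. If $\sigma y=[b]y$, then $\sigma$ fixes $j(E)$, and a scalar multiple $\gamma$ of its action on the Tate module of $E$ satisfies
\begin{equation}\label{eq:matrix}
\gamma P=P,\qquad\det\gamma\equiv b\pmod{N'}.
\end{equation}
Also, if $\sigma$ fixes $j(E)$ and acts as a scalar on $E[\ell N]$, then it fixes $y$.

\section{Arguments with the isogeny tree}\label{sec:tree}

Let $E_0/\Qbar$ be a non-CM curve with $\ell$-adic Tate module $L_0$. Put $V=L_0\otimes\Q_\ell$ and $k=\Q(j(E_0))$. The $j$-invariants of the curves linked to $E_0$ by an isogeny of $\ell$-power degree correspond bijectively to the homothety classes of lattices in $V$, that is, to the vertices of the tree of $\PGL(V)$. Let $\cG\subseteq\Gal(\Qbar/\Q)$ be the stabilizer of this set of $j$-invariants. Composing $\sigma\in\cG$ with an isogeny $E_0^\sigma\to E_0$ of $\ell$-power degree defines a homomorphism
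\[
\rho:\cG\to\PGL(V).
\]
It induces the Galois action on the vertices, so all its orbits on the tree are finite.

Identify $G$ with $\PGL(L_0)$, so that $\rho^{-1}(G)=\Gal(\Qbar/k)$. Put $H=\rho(\cG)\cap G_2$, and let $H_m$ be its image in $G/G_m$.

Let $X\in\End(L_0)$ be non-scalar modulo $\ell$. Choose $v$ such that $v,Xv$ is a basis of $L_0$, and let $L$ be the neighbouring lattice with basis $v/\ell,Xv$. Note that
\begin{equation}\label{eq:lattices}
\ell\End(L_0)\subseteq\End(L),\qquad\ell\End(L)\subseteq\End(L_0).
\end{equation}

\begin{lemma}\label{lem:dichotomy}
There are $c_1>0$ and an integer $C_1\geq2$ with the following property. Let $m\geq2$, and suppose that every element of $H$ is represented modulo $\ell^m$ by an element of $\Z_\ell+\Z_\ell X$. Then one of the following holds:
\begin{enumerate}
\item[\textup{(a)}] $[k:\Q]\cdot\#H_m\geq c_1\ell^{2m}$;
\item[\textup{(b)}] $m\geq C_1+4$, and there are $\gamma\in\rho(\cG)$ and $\delta\in H\setminus G_{C_1}$, represented by matrices in $\GL(L)$, with $\tr\gamma\equiv\tr(\gamma\delta)\equiv0\pmod{\ell^{m-2}}$.
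\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (a) fails. By taking $c_1$ small, we may assume that $m$ exceeds any given constant. Put $N=\ell^{m-2}$, and let $E$ be the curve with Tate module $L$. For $x\in\Z$, the vector $w_x=v/\ell+xXv$ defines a point $P_x$ of order $N$ on $E$. Choose $\zeta$ and put $y_x=(E,P_x,\zeta)\in Y_N(\Qbar)$.

By \eqref{eq:lattices}, the group $\rho^{-1}(G_m)$ fixes $y_x$. So $y_x$ has degree $O([k:\Q]\cdot\#H_m)$, and Proposition~\ref{prop:global} applies if $c_1$ is small. By \eqref{eq:matrix} we get $\gamma_x\in\rho(\cG)$, represented in $\GL(L)$, with
\[
\gamma_xw_x\equiv w_x\pmod{NL},\qquad\det\gamma_x\equiv-1\text{ or }u\pmod{N'}.
\]

We first examine an element $\delta\in H$ with $\delta w_x\equiv w_x\pmod{NL}$. Write $\delta\equiv\alpha+\beta X\pmod{\ell^m}$. The vectors $w_x,\ell Xw_x$ are a basis of $L$, so $\alpha\equiv1\pmod N$ and $\beta\equiv0\pmod{\ell N}$. Hence
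\begin{equation}\label{eq:stabilizer}
\delta\equiv1\pmod{N\End(L)},\qquad\det\delta\equiv1\pmod{N'}.
\end{equation}

Suppose that $\det\gamma_x\equiv u$. In the same basis,
\[
\gamma_x\equiv\begin{pmatrix}1&b\\0&1\end{pmatrix}\pmod{N/\ell}.
\]
Let $s=\#\PGL_2(\Z/\ell^3\Z)$. Then $\gamma_x^s\in H$ by \eqref{eq:lattices}, so \eqref{eq:stabilizer} gives $sb\equiv0\pmod{N/\ell}$. As $m$ is large, $\gamma_x\equiv1$ modulo $\ell^3\End(L)$. Thus $\gamma_x$ itself lies in $H$, and its determinant contradicts \eqref{eq:stabilizer}. We conclude that $\det\gamma_x\equiv-1$, and hence $\tr\gamma_x\equiv0\pmod N$, for every $x$.

Among $x=0,\dots,2s$ there are three values $x_1,x_2,x_3$ for which the $\gamma_x$ have the same image in $\PGL(L/\ell^3L)$. Put $\gamma=\gamma_{x_1}$ and $\delta_i=\gamma^{-1}\gamma_{x_i}\in H$. If both $\delta_2$ and $\delta_3$ lie in $G_{C_1}$, the quadratic polynomial $x\mapsto\det_L(w_x,\gamma w_x)$ vanishes modulo $\ell^{C_1-1}$ at three distinct integers in $[0,2s]$. For $C_1$ large enough, all its coefficients then vanish modulo $\ell^2$. This makes $\gamma$ a unit scalar on $L/\ell^2L$, contrary to $\tr\gamma\equiv0$. So (b) holds with $\delta=\delta_2$ or $\delta=\delta_3$.
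\end{proof}

\section{The proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n\geq6$. The isogeny gives a path of length $n$ in the tree of lattices, with all its curves and isogenies defined over $K$.

Suppose first that $E$ has CM by a field in which $\ell$ does not split. The lattices stable under the maximal order form a vertex or an edge, and the distance from this set is the $\ell$-adic valuation of the conductor of the endomorphism ring. Some end of the path is at distance $t\geq(n-1)/2$. The class number formula for orders gives $d\geq\ell^t/3$, as required.

Now suppose that $E$ has no CM. Call an interior vertex of the path \emph{reflected} if some element of $\cG$ fixes it and exchanges its two neighbours on the path. Two adjacent vertices cannot both be reflected. Indeed, the product of the two elements would move an oriented edge two steps forward along the path. It would then be a hyperbolic automorphism of the tree, with infinite orbits.

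We can therefore choose a non-reflected vertex $E_0$ at distance at least $r=\lfloor n/2\rfloor-1$ from both ends. We use the notation of Section~\ref{sec:tree} for $E_0$. Choose a basis of $L_0$ whose apartment contains the path. Then $k\subseteq K$, and $\rho(\Gal(\Qbar/K))$ is diagonal modulo $\ell^r$. Let $m$ be the largest integer in $[2,r]$ such that $H$ is diagonal modulo $\ell^m$. We claim that
\begin{equation}\label{eq:degree}
d\geq[k:\Q]\,\ell^{r-m}.
\end{equation}
This is clear if $m=r$. Otherwise, choose $h\in H$ whose off-diagonal part has valuation exactly $m$, and write $h=\exp Z$ with $Z\in\ell^2\End(L_0)$. By Cayley--Hamilton, $h^i=\alpha_i+\beta_iZ$ with $\beta_i/i$ a unit. So $h^i$ is not diagonal modulo $\ell^r$ for $0<i<\ell^{r-m}$. Hence $[K:k]\geq\ell^{r-m}$, which proves \eqref{eq:degree}.

Apply Lemma~\ref{lem:dichotomy} with $X=\operatorname{diag}(1,0)$, and suppose that (b) holds. Up to a scalar, $\delta\equiv\operatorname{diag}(t,1)\pmod{\ell^m}$ with $t\not\equiv1\pmod{\ell^{C_1}}$. The two trace conditions show that the diagonal entries of $\gamma$ are divisible by $\ell^{m-1-C_1}$, and so by $\ell^3$. By \eqref{eq:lattices}, the antidiagonal part $\gamma'$ of $\gamma$ lies in $\GL(L)$ and agrees with $\gamma$ on all vertices within distance $2$ of $L$.

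Now $\gamma'$ reverses the apartment. It fixes $L$, which lies off the apartment and is adjacent to $L_0$. So $\gamma'$ fixes $L_0$ and exchanges its two neighbours on the path. The same then holds for $\gamma$, contrary to the choice of $E_0$.

Thus (a) holds. Since $H_m$ is diagonal, $\#H_m\leq\ell^m$, and so $[k:\Q]\geq c_1\ell^m$. By \eqref{eq:degree} we get $d\geq c_1\ell^r\gg\ell^{n/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
If $E$ has CM by an order in $F$, then $KF$ contains the ray class field of $F$ modulo $\ell^n$ (see \cite{CP}). This gives $d\geq\frac16\#(\mathcal O_F/\ell^n)^\times\gg\ell^{2n}$.

Otherwise take $E_0=E$ in Section~\ref{sec:tree}, and assume that $n\geq2$. For $i\geq2$, the $\ell$-th power map embeds the $\F_\ell$-vector space
\[
V_i=(H\cap G_i)/(H\cap G_{i+1})
\]
into $V_{i+1}$. Let $m\in[2,n]$ be maximal such that $\dim V_i\leq1$ for $2\leq i<m$. Then $H_m$ is cyclic, and $\dim V_i\geq2$ for $m\leq i<n$. As $\Gal(\Qbar/K)$ acts trivially on $E[\ell^n]$,
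\[
d\geq[k:\Q]\cdot\#H_n\geq[k:\Q]\cdot\#H_m\cdot\ell^{2(n-m)}.
\]
A generator of $H_m$ and all its powers lie in $\Z_\ell+\Z_\ell X$ modulo $\ell^m$, for some $X$ that is non-scalar modulo $\ell$. So Lemma~\ref{lem:dichotomy} applies, and in case (a) we are done.

In case (b), both $\gamma$ and $\gamma\delta$ have square $1$ in $\PGL(L/\ell^{m-2}L)$. The commutator $h=\gamma\delta^{-1}\gamma^{-1}\delta$ is therefore congruent to $\delta^2$ modulo $G_{m-3}$. It follows that $h\in G_2\setminus G_{C_1+1}$, so $h$ has order at least $\ell^{n-C_1}$ modulo $G_n$. Moreover $h=\rho(\sigma)$ for a commutator $\sigma\in\cG$, and this $\sigma$ fixes $k(\mu_{\ell^n})$. The Weil pairing gives $k(\mu_{\ell^n})\subseteq K$. Hence
\[
d\geq[\Q(\mu_{\ell^n}):\Q]\cdot[K:k(\mu_{\ell^n})]\geq(\ell-1)\ell^{n-1}\cdot\ell^{n-C_1}.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:sharp}
Fix an imaginary quadratic field $F$ and a curve $E$ with CM by $\mathcal O_F$ over the Hilbert class field of $F$. Galois acts on $E[\ell^s]$ through $(\mathcal O_F/\ell^s)^\times$, so the full $\ell^s$-torsion is defined in degree $O(\ell^{2s})$. Thus Theorem~\ref{thm:full} is optimal.

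The action becomes scalar over a field of degree $O(\ell^s)$. Over that field, the quotients of $E$ by two independent cyclic subgroups of order $\ell^s$ are linked by a cyclic isogeny of degree $\ell^{2s}$. Taking $\ell$ inert in $F$ shows that Theorem~\ref{thm:main} is optimal. If instead $\ell=\mathfrak l\overline{\mathfrak l}$ splits, the cyclic subgroups $E[\mathfrak l^n]$ are all defined over one field, so these curves must be excluded. We do not claim that either exponent is optimal for non-CM curves alone.
\end{remark}

\end{document}
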